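\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newcommand{\g}{\mathfrak g}
\newcommand{\fa}{\mathfrak a}
\newcommand{\W}{\mathcal W}
\newcommand{\K}{\mathcal K}
\newcommand{\Y}{\mathcal Y}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\Hom}{\operatorname{Hom}}

\title{Constrained WZWN Models at Any Non-Critical Level\\ and Quantum Exchange Algebra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Constrained WZWN models are studied by the BRST method for any simple Lie algebra, any nilpotent constraint and any non-critical level. Their conformal blocks are shown to differ by a unipotent matrix from solutions of a Knizhnik-Zamolodchikov equation with a nilpotent constant term. It follows that imposing the constraints commutes with fusion and is a braided tensor functor, rational levels included. The conformal primaries satisfy a quantum exchange algebra. At irrational levels the functor is an equivalence onto its image, and the exchange matrix is the $R$-matrix of the quantum group. The results on fusion and exchange of Weyl modules hold also for supergroups such as $PSL(2|2)$ and $PSL(4|4)$.
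\end{abstract}

\section{Introduction}

Constraining the currents of a WZWN model turns its current algebra into a $W$ algebra \cite{BO,FF,Fe}. Exchange algebras have long been known for the Liouville and Toda theories \cite{GN} and for the unconstrained model \cite{MR}. Aoyama and Ishii \cite{AI} set up Poisson brackets for a family of constrained $SL(N)$ models and found a conformal primary obeying a classical exchange algebra. This was extended to other simple groups in \cite{AI2}. The quantum deformation of the algebra and the case of supergroups were left open in \cite{AI}.

The quantum problem has an easy half and a hard half. A chiral vertex operator of the WZWN model descends to the BRST cohomology. But one has to show that the descended operators do not degenerate, and that the constrained model has no others. That is, the reduction $H$ should commute with the fusion product $\boxtimes$. For the principal constraint this belongs to a conjecture of Aganagic, Frenkel and Okounkov \cite{AFO}.

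At irrational levels the problem was recently treated by Creutzig, Dhillon and Nakatsuka \cite{CDN} for simply-laced algebras with any constraint, and by Arakawa and Li \cite{AL} for all simple Lie algebras with the principal constraint. Both proofs rest on semisimplicity, which fails in general at rational levels. There, results exist for the simple exceptional $W$ algebras at admissible levels \cite{ACF}, and for $sl(2)$. In the latter case McRae and Yang \cite{MY} constructed a braided tensor functor at admissible levels, which Xu \cite{Xu} identified with the reduction.

Here we remove the restrictions on the algebra, the constraint and the level together. Let $\g$ be a simple Lie algebra or a basic Lie superalgebra, and let the level $k$ be any complex number with $\kappa=k+h^\vee\ne0$. For any nilpotent constraint with a good grading we show the following.
\begin{enumerate}
\item[(I)] Reduction of chiral vertex operators gives an isomorphism
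\begin{equation}
H(M_1)\boxtimes H(M_2)\cong H(M_1\boxtimes M_2) \label{main}
\end{equation}
whenever $M_1,M_2$ have finite filtrations by Weyl modules. If $\g$ is a Lie algebra, it holds for all $M_1,M_2$ in the Kazhdan-Lusztig category $\K$ defined in section 2.
\item[(II)] The fields obtained from Weyl modules satisfy an exchange algebra, governed by the Knizhnik-Zamolodchikov (KZ) equation (\ref{KZf}). If $\g$ is a Lie algebra, $H$ is a braided tensor functor on $\K$.
\item[(III)] If $\g$ is a Lie algebra and $\kappa\notin\mathbb Q$, then $H$ is fully faithful and the exchange algebra takes the $R$-matrix form anticipated in \cite{AI}.
\end{enumerate}
The equivalences induced by $H$ in \cite{CDN,AL} are special cases of (III).

Several tools are borrowed. The map from the BRST cohomology to Whittaker coinvariants, the reduction of intertwining operators, and a finiteness argument for their products appear in \cite{AL} for the principal constraint. Our construction of the unconstrained fusion product adapts that of Kazhdan and Lusztig \cite{KL}. The dimension bound on fusion products is due to Nahm and Miyamoto \cite{Na}. The new step is the triangular relation (\ref{GU}). It overcomes a difficulty pointed out in \cite{AL}, that the ground states of a Weyl module are in general not BRST closed. With it a comparison of characters can replace semisimplicity.

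Section 2 collects the known material. In section 3 we relate the conformal blocks of the constrained and unconstrained models. Section 4 proves (I), first for modules filtered by Weyl modules and then in general. Section 5 proves (II) and (III). The cohomology of Weyl modules is computed in appendix A.

\section{Summary of constrained WZWN models}

\subsection{Constraints and the classical exchange algebra}

Let $(\,|\,)$ be the non-degenerate even invariant form of $\g$, and let $2h^\vee$ be the value of the Casimir in the adjoint representation. For a Lie algebra long roots have square $2$. Signs due to parity follow the usual rule, and we write $\pm$ where they play no role.

A constraint is specified by even elements $x,f\in\g$ forming a good pair. This means that ${\rm ad}\,x$ defines a grading $\g=\oplus_{j\in\frac12\mathbb Z}\g_j$, that $f\in\g_{-1}$, and that ${\rm ad}f:\g_j\to\g_{j-1}$ is injective for $j\ge\frac12$ and surjective for $j\le\frac12$. Every even nilpotent $f$ has such an $x$, taken from an $sl(2)$ triple. The constraints are
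\begin{equation}
J^a+(f|a)=0,\qquad a\in\g_{\ge1}. \label{con}
\end{equation}
In \cite{AI} the element $x$ is called $T^{U(1)}$. The irreducibly constrained $SL(N_1+N_2)$ model has
\begin{equation}
x=\frac1{N_1+N_2}\,{\rm diag}(N_2{\bf 1}_{N_1},-N_1{\bf 1}_{N_2}), \label{xN}
\end{equation}
and the pair is good when the constant matrix $f$ has maximal rank. The model based on $SL(N)/U(1)^{N-1}$ corresponds to the principal $f$.

The conformal primary of \cite{AI} is $\Psi=gv$, where $v$ is a vector annihilated by $\g_{>0}$. With $\sigma_{12}=\sigma_1-\sigma_2$ it obeys
\begin{equation}
\{\Psi(\sigma_1)\overset{\otimes}{,}\Psi(\sigma_2)\}=\frac{2\pi}k\big[\theta(\sigma_{12})r^++\theta(-\sigma_{12})r^-\big]\Psi(\sigma_1)\otimes\Psi(\sigma_2). \label{CEA}
\end{equation}
Here $r^+=\sum_{\alpha>0}e_\alpha\otimes e_{-\alpha}+\frac12\sum_i h_i\otimes h^i$ in dual bases, and $r^-=-r^+_{21}$.

\subsection{Modules and chiral vertex operators}

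Any field is expanded as $A(z)=\sum_mA_{(m)}z^{-m-1}$, and the modes with $m<0$ are called creation modes. The creation modes of the currents span $\fa=t^{-1}\g[t^{-1}]$. The Sugawara tensor is denoted by $S(z)=\sum_m S_mz^{-m-2}$.

The category $\K$ consists of the finitely generated $\hat\g$-modules of level $k$ which are direct sums of generalized eigenspaces of $S_0$, with finite total dimension below any bound on the real part of the eigenvalue. Jordan blocks are allowed. A Weyl module is induced from a finite-dimensional $\g$-module $E$ on which $t\g[t]$ acts by zero. The case $E=\mathbb C$ is the vacuum module $V$.

We call $M\in\K$ {\it standard} of rank $r$ if it is free of rank $r$ over $U(\fa)$. Then $M=U(\fa)\otimes E$, where we choose for $E$ a complement of $\fa M$ graded by the generalized eigenvalues of $S_0$ and $J^x_{(0)}$. A lowest generalized eigenspace of $S_0$ generates a Weyl submodule with standard quotient. So the standard modules are those with a finite filtration by Weyl modules. Every $M\in\K$ is a quotient of a standard module, namely the one induced from a finite-dimensional $\g[t]$-submodule generating $M$.

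By a chiral vertex operator we mean an intertwining operator $\Y(u,z):M_2\to M_3$, $u\in M_1$, with logarithms allowed \cite{HLZ}. It is {\it surjective} if the coefficients of all $\Y(u_1,z)u_2$ span $M_3$. It is {\it universal} if every chiral vertex operator on $M_1,M_2$ equals $\phi\circ\Y$ for a unique module map $\phi$. In that case $M_3=M_1\boxtimes M_2$. The same definitions apply to $W$ algebras. Target modules are always graded by generalized conformal weights, bounded below in each class modulo $\frac12\mathbb Z$.

\subsection{BRST reduction}

We follow \cite{KW}. Choose a basis $u_\alpha\in\g_{j_\alpha}$ of $\g_{>0}$. Let $F$ be the Fock space of ghosts $b_\alpha,c^\alpha$ and of neutral free fields $\Phi_\alpha$, the latter present for $j_\alpha=\frac12$. Put
\begin{equation}
\tilde J^a=J^a+(f|a),\qquad a\in\g .
\end{equation}
The BRST charge $Q$ acts on $C(M)=M\otimes F$. It is the mode $d_{(0)}$ of
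\[
d=\sum_\alpha\pm\tilde J^{u_\alpha}c^\alpha-\frac12\sum_{\alpha,\beta}\pm :b_{[u_\alpha,u_\beta]}c^\alpha c^\beta:+\sum_{j_\alpha=1/2}c^\alpha\Phi_\alpha .
\]
We write $H^i(M)$ for the cohomology at ghost number $i$, and $H(M)=H^0(M)$. The $W$ algebra is $\W=H(V)$, and $H(M)$ is a $\W$-module.

The improved energy-momentum tensor $L=S+\partial J^x+L^F$ commutes with $Q$. {\it Weight} will always mean generalized eigenvalue of $L_0$, and $\ch$ is the corresponding character. The weights of $J^a$ ($a\in\g_j$), $b_\alpha$, $c^\alpha$, $\Phi_\alpha$ are $1-j$, $1-j_\alpha$, $j_\alpha$, $\frac12$. Since $(f|a)$ vanishes unless $j=1$, the field $\tilde J^a$ has weight $1-j$ too. The algebra $\W$ has non-negative weights, with only the vacuum at weight $0$. For a $\W$-module $N$ we denote by $C_1(N)$ the span of the vectors $A_{(-p)}w$, where $p\ge1$, $w\in N$ and $A\in\W$ has positive weight.

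For Lie algebras Arakawa \cite{Ar} proved that $H^i(M)=0$ for $i\neq0$, at any level, if $M$ is a graded module on which $\g$ acts locally finitely and $t\g[t]$ locally nilpotently. So $H$ is exact on such modules. We use this only in subsection 4.3.

Finally let $\Y$ be a chiral vertex operator of the unconstrained model. Multiplying it by the vertex operator of $F$ gives one for the spaces $C(M_i)$, again called $\Y$. The commutator formula for the mode $d_{(0)}$ reads $[Q,\Y(u,z)]=\Y(Qu,z)$. Hence $\Y$ induces a chiral vertex operator of the constrained model,
\[
\Psi(w,z):H(M_2)\to H(M_3),\qquad w\in H(M_1).
\]

\section{Conformal blocks of constrained WZWN models}

\subsection{A projection compatible with the constraints}

We call $\tilde J^a,b_\alpha,c^\alpha,\Phi_\alpha$ the basic fields. Let $I(M)\subset C(M)$ be the sum of the images of their creation modes, and consider the projection
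\begin{equation}
\pi:C(M)\longrightarrow M_f\equiv C(M)/I(M)=M\Big/\sum_{a,\,p\ge1}\tilde J^a_{(-p)}M .
\end{equation}
The space $M_f$ of Whittaker coinvariants is graded by weight and has ghost number $0$. The shift $J\to\tilde J$ affects only the modes $J_{(-1)}$, which never arise as commutators in $\fa$. So it is an automorphism of $U(\fa)$. For a standard module we may therefore identify $M_f$ with $E$.

We shall show that $\pi$ passes to the cohomology. In the formula
\[
(:\!AB\!:)_{(-p)}=\sum_{m<0}A_{(m)}B_{(-p-m-1)}\pm\sum_{m\ge0}B_{(-p-m-1)}A_{(m)},\qquad p\ge1,
\]
every term has a creation mode on the left. Consider a normal-ordered polynomial in the basic fields and their derivatives without constant term. By induction its creation modes map $C(M)$ into $I(M)$.

This applies to $QA$ for each basic field $A$. By ghost number only $Qb_\alpha$ could have a constant term, and it is a sum of $\pm\tilde J^{u_\alpha}$, a ghost bilinear and possibly $\pm\Phi_\alpha$. This is the reason for shifting the currents. Hence $QI(M)\subset I(M)$, and $\pi Q=0$ by ghost number. A representative of an element of $\W$ of positive weight has no constant term either. We thus get a map
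\begin{equation}
\pi:H(M)/C_1(H(M))\longrightarrow M_f. \label{pi}
\end{equation}

In appendix A we show that {\it for a standard module the map (\ref{pi}) is bijective, and}
\begin{equation}
\ch H(M)=\ch\W\cdot\ch M_f . \label{char}
\end{equation}
So for $v\in E$ we can choose a cocycle $\psi_v$, linear in $v$ and of the same weight, with $\pi(\psi_v)=v$. We write $\Psi_v(z)=\Psi(\psi_v,z)$.

Suppose that $M$ is a Weyl module with irreducible $E$, that $\g_{>0}v=0$ and that $xv=jv$. Then $Qv=0$, and we may take $\psi_v=v$. It is annihilated by $L_m$ for $m>0$ and has the weight
\begin{equation}
\Delta=\frac{C_E}{2\kappa}-j,
\end{equation}
where $C_E$ is the value of the Casimir. For the fundamental representation and the grading (\ref{xN}) this is $\frac{N^2-1}{2N\kappa}-\frac{N_2}N$ with $N=N_1+N_2$. As $k\to\infty$ it tends to the classical weight found in \cite{AI}. For the other vectors $v\in E$ the cocycle $\psi_v$ contains descendants.

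\subsection{Ward identities and a triangular matrix}

Let $M_i=U(\fa)\otimes E_i$, $i=1,\dots,n$, be standard modules. Take any chain of chiral vertex operators leading from $V$ to a module $M_0\in\K$. For $u_i\in C(M_i)$ put
\[
\langle u_1\otimes\cdots\otimes u_n\rangle=\pi\big(\Y_1(u_1,z_1)\cdots\Y_n(u_n,z_n)|0\rangle\big).
\]
For the moment this is a formal series, with $z_{ij}^{-1}=(z_i-z_j)^{-1}$ expanded in $|z_1|>\dots>|z_n|$. Its restriction to $E_1\otimes\cdots\otimes E_n$ is denoted by $G(z)$. It involves no ghosts.

We shall show that {\it the blocks of the constrained model are}
\begin{equation}
\pi\big(\Psi_{v_1}(z_1)\cdots\Psi_{v_n}(z_n)|0\rangle\big)=G(z)\,U(z)\,(v_1\otimes\cdots\otimes v_n), \label{GU}
\end{equation}
{\it where $U(z)$ is a unipotent matrix, polynomial in the $z_{ij}^{-1}$ and independent of the $\Y_i$.}

Insert $(w-z_i)^{-p}A(w)$, with $A$ a basic field and $p\ge1$, and sum the residues in $w$. The contour at infinity gives only creation modes standing on the far left, and $\pi$ kills them. Therefore
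\begin{equation}
\langle\cdots A_{(-p)}u_i\cdots\rangle=-\sum_{j\ne i}\sum_{m\ge0}\pm\binom{-p}{m}z_{ji}^{-p-m}\langle\cdots u_i\cdots A_{(m)}u_j\cdots\rangle . \label{Ward}
\end{equation}
Each $C(M_i)$ has a basis of ordered monomials in the creation modes of basic fields acting on $E_i$. Given a tensor product of basis vectors, take the first factor containing a mode, remove its leftmost mode by (\ref{Ward}), and expand the result in the basis again.

This procedure terminates. To see it, introduce the auxiliary grading
\begin{equation}
D=S_0+D^F, \label{D}
\end{equation}
where $D^F$ grades $F$ as if every free field had weight $\frac12$. The real part of $D$ is bounded below on $C(M_i)$. Removing a creation mode from a basis vector lowers the largest value of ${\rm Re}\,D$ occurring in it by at least $\frac12$. A mode $A_{(m)}$ with $m\ge0$ does not raise this value, nor does expansion in the basis. So after finitely many steps we have
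\begin{equation}
\langle u_1\otimes\cdots\otimes u_n\rangle=G(z)\Big(\pi(u_1)\otimes\cdots\otimes\pi(u_n)+\sum_{l\ge1}\rho_l\Big). \label{red}
\end{equation}
Here $\rho_l$ is a homogeneous polynomial of degree $l$ in the $z_{ij}^{-1}$ with values in $E_1\otimes\cdots\otimes E_n$. The first term is as written because every use of (\ref{Ward}) brings at least one factor $z_{ij}^{-1}$.

Now we count weights. Since $A$ has a definite weight, the vector multiplying $z_{ji}^{-p-m}$ in (\ref{Ward}) has total weight lower by $p+m$ than the vector on the left. So the weight of $\rho_l$ is that of $u_1\otimes\cdots\otimes u_n$ minus $l$. Putting $u_i=\psi_{v_i}$ we obtain (\ref{GU}) with
\[
U(z)=1+\sum_{l\ge1}U_l(z),
\]
where $U_l$ lowers the weight by $l$. On the finite-dimensional space $E_1\otimes\cdots\otimes E_n$ the matrix $U-1$ is thus nilpotent. In particular $U^{-1}$ is polynomial in the $z_{ij}^{-1}$, at every non-critical level.

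\section{Fusion in constrained WZWN models}

\subsection{Fusion before imposing the constraints}

Let $M_1,M_2$ be standard of ranks $r_1,r_2$. We shall construct {\it a surjective chiral vertex operator from $M_1,M_2$ to a standard module $M_3$ of rank $r_1r_2$.} For Lie algebras with $\kappa\notin\mathbb Q_{\ge0}$ this goes back to \cite{KL}. Only $\kappa\ne0$ is needed below. For later use we begin with $n$ standard modules placed at distinct points $z_1,\dots,z_n$.

Let $\mathcal O$ be the ring of rational functions of $t$ with poles only at these points and at $\infty$. Let $\mathcal O_p$ consist of those which are $O(t^{-p})$ at $\infty$. The Lie algebra $\g\otimes\mathcal O$ acts on $X=M_1\otimes\cdots\otimes M_n$ by expansion at the $z_i$. By the residue theorem its central term is that of $\g((t^{-1}))$ at level $k$.

The functions $(t-z_i)^{-p}$, $p\ge1$, form a basis of $\mathcal O_1$. The element $a\otimes(t-z_i)^{-p}$ acts by $J^a_{(-p)}$ on $M_i$ and by non-negative modes on the other factors. Comparing the terms of highest total $S_0$ and using the Poincar\'e-Birkhoff-Witt (PBW) theorem, we find
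\[
X=U(\g\otimes\mathcal O_1)\otimes E,\qquad E=E_1\otimes\cdots\otimes E_n .
\]
Let $X_p$ be spanned by the vectors $(a_1\otimes\varphi_1)\cdots(a_s\otimes\varphi_s)v$ with $v\in E$, $\varphi_i\in\mathcal O_{p_i}$, $p_i\ge1$ and $\sum p_i\ge p$. For $p\le0$ this is $X$. Since $\mathcal O_p/\mathcal O_{p+1}$ is one-dimensional, the PBW theorem gives
\begin{equation}
X_p/X_{p+1}=U(\fa)_p\otimes E, \label{gr}
\end{equation}
where $U(\fa)_p$ is the part of degree $p$ in $t^{-1}$.

If $\varphi=O(t^m)$, then $a\otimes\varphi$ maps $X_p$ into $X_{p-m}$, as one sees by commuting its polynomial part to the right. Hence $\g((t^{-1}))$ acts continuously at level $k$ on the completion $\hat X=\varprojlim X/X_p$. The term $J_{(-m)}J_{(m)}$ of the Sugawara operator maps $\hat X$ into $\hat X_m$. So the series for $S_0$ converges and preserves each $\hat X_p$, and the usual computation gives $[S_0,J_{(m)}]=-mJ_{(m)}$.

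On the space (\ref{gr}) the eigenvalues of $S_0$ are therefore $p$ plus its finitely many eigenvalues on $X/X_1$. Any given eigenvalue occurs for only finitely many $p$. Consequently $\hat X$ is the direct product of finite-dimensional generalized eigenspaces. Their direct sum is a $\hat\g$-module. By (\ref{gr}) it is free over $U(\fa)$ on a homogeneous lift of $X/X_1$, so it is standard of rank $\dim E$.

Now take $n=2$ and $(z_1,z_2)=(1,0)$, and call this module $M_3$. The natural map $\iota:X\to\hat X$ commutes with $\g\otimes\mathcal O$. This is the Jacobi identity for the currents. It extends to their normal-ordered products by inserting several currents and taking residues at coinciding points, as in \cite[chapter 9]{FB}. So $\iota$ is an intertwining map at the point $1$. Such maps correspond bijectively to chiral vertex operators \cite{HLZ} through
\[
\Y(u_1,z)u_2=z^{S_0}\iota(z^{-S_0}u_1\otimes z^{-S_0}u_2).
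\]
This $\Y$ is surjective because the image of $X$ is dense in $\hat X$.

\subsection{Fusion after imposing the constraints}

Let $\Psi$ be the reduction of the operator $\Y$ just constructed. We shall show in three steps that {\it $\Psi$ is universal.}

Firstly, $\Psi$ is surjective. Use subsection 3.2 with $n=2$ and $(z_1,z_2)=(z,0)$. Since $\Y$ is surjective, (\ref{red}) shows that the coefficients of $G(z)$ span $(M_3)_f$. Since $U^{-1}$ is polynomial in $z^{-1}$, so do the coefficients of $G(z)U(z)$. By (\ref{GU}) and the bijectivity of (\ref{pi}), the submodule spanned by the coefficients of $\Psi$ maps onto $H(M_3)/C_1(H(M_3))$. By induction on the weight it is all of $H(M_3)$.

Secondly, if $\mathcal Z$ is any surjective chiral vertex operator from $H(M_1),H(M_2)$ to a $\W$-module $N$, then
\begin{equation}
\dim N/C_1(N)\le r_1r_2,\qquad \ch N\le\ch\W\cdot\ch\big(N/C_1(N)\big), \label{bound}
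\end{equation}
the second inequality holding coefficient by coefficient.

The first inequality is the bound of \cite{Na}, whose proof we recall. Let $\xi$ be a functional on $N$ which vanishes on $C_1(N)$ and is supported on finitely many weights. The functions $\xi(\mathcal Z(w_1,z)w_2)$ are finite sums of terms $z^s(\log z)^m$. They obey (\ref{Ward}) for every $A\in\W$ of positive weight. By induction on the total weight they are combinations of the $r_1r_2$ functions $\xi(\mathcal Z(\psi_{v_1},z)\psi_{v_2})$, with coefficients in $\mathbb C[z^{-1}]$ independent of $\xi$. Taking $w_1=L_{-1}\psi_{v_1}$ shows that these functions solve a fixed linear system of first order and rank $r_1r_2$. The solution determines $\xi$, because $\mathcal Z$ is surjective. This proves the bound.

For the second inequality we use Li's filtration \cite{Li}. Its $p$-th term is spanned by the vectors $A^1_{(-1-p_1)}\cdots A^s_{(-1-p_s)}w$ with $p_i\ge0$ and $\sum p_i\ge p$. It is finite on each weight space. By \cite{Li}, ${\rm gr}\,\W$ is a (super)commutative algebra and ${\rm gr}N$ is a module over it, generated by the component $p=0$. The quotient of ${\rm gr}N$ by the action of the elements of positive weight is thus $N/C_1(N)$. By induction on the weight a homogeneous lift of this quotient generates ${\rm gr}N$. This gives the inequality.

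Thirdly, let $\mathcal Z$ be an arbitrary chiral vertex operator from $H(M_1),H(M_2)$ to $N$. Let $N'\subset N\oplus H(M_3)$ be the submodule spanned by the coefficients of $\mathcal Z\oplus\Psi$. By the first step the projection $N'\to H(M_3)$ is onto. It induces a surjection $N'/C_1(N')\to(M_3)_f$. The target has dimension $r_1r_2$, so by (\ref{bound}) this surjection is bijective. Then (\ref{bound}) and (\ref{char}) give
\[
\ch N'\le\ch\W\cdot\ch(M_3)_f=\ch H(M_3).
\]
Hence $N'\to H(M_3)$ is an isomorphism. That is, $N'$ is the graph of a module map $\phi:H(M_3)\to N$, and $\mathcal Z=\phi\circ\Psi$. The map $\phi$ is unique by the first step.

The argument includes the case $x=f=0$, where $H$ is the identity. There it says that $\Y$ itself is universal, so that $M_3=M_1\boxtimes M_2$. We have proved (\ref{main}) for standard modules, for Lie algebras and superalgebras alike.

\subsection{Generalization to arbitrary modules}

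In this subsection $\g$ is a Lie algebra, so that $H$ is exact \cite{Ar}. Write $M_i=P_i/N_i\in\K$ with $P_i$ standard, $i=1,2$. Let $\Y$ be the universal operator with target $P_3=P_1\boxtimes P_2$, and let $\Psi$ be its reduction.

Let $N_3\subset P_3$ be spanned by the coefficients of $\Y(N_1,z)P_2$ and $\Y(P_1,z)N_2$. Let $T\subset H(P_3)$ be spanned by those of $\Psi(H(N_1),z)H(P_2)$ and $\Psi(H(P_1),z)H(N_2)$. Exactness and the two universal properties give
\[
M_1\boxtimes M_2=P_3/N_3,\qquad H(M_1)\boxtimes H(M_2)=H(P_3)/T .
\]
So we must show $T=H(N_3)$. The inclusion $T\subset H(N_3)$ is clear.

For the converse, note that $N_1$ is a sum of images of standard modules $P'$. For each of them the restriction of $\Y$ equals $\phi\circ\Y'$, where $\Y'$ is universal and $\phi:P'\boxtimes P_2\to P_3$. The reduction of $\Y'$ is surjective by subsection 4.2. Hence the image of $H(\phi)$ lies in $T$. The same holds with the two factors interchanged. The images of all these maps $\phi$ add up to $N_3$. Since $H$ is exact and commutes with direct sums, the images of the $H(\phi)$ add up to $H(N_3)$. Thus $T=H(N_3)$, and (I) is proved.

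\section{A quantum exchange algebra}

\subsection{The KZ equation with constraints}

Let $M_1,\dots,M_n$ be Weyl modules, with $\g$ again allowed to be a superalgebra. Using universal operators form
\[
P(u_1\otimes\cdots\otimes u_n)=\Y_1(u_1,z_1)\cdots\Y_n(u_n,z_n)|0\rangle .
\]
Its coefficients span $M_0=M_1\boxtimes(M_2\boxtimes\cdots)$, which is standard of rank $r_1\cdots r_n$.

Let $\Omega=\sum_at^a\otimes t_a$ be the Casimir tensor. On $E_i$ we have $\kappa S_{-1}=\sum_aJ^{t^a}_{(-1)}t_a$. Deforming the contour as in \cite{KZ} we get, for $v\in E_1\otimes\cdots\otimes E_n$,
\begin{equation}
\kappa\,\partial_iP(v)=\sum_{j\ne i}\frac{P(\Omega_{ij}v)}{z_{ij}}+\sum_{m\ge0}\sum_az_i^m\,J^{t^a}_{(-m-1)}P\big((t_a)_iv\big). \label{KZ}
\end{equation}
Under $\pi$ the mode $J^{t^a}_{(-m-1)}$ becomes $-\delta_{m0}(f|t^a)$. Therefore
\begin{equation}
\kappa\,\partial_iG=G\Big(\sum_{j\ne i}\frac{\Omega_{ij}}{z_{ij}}-f_i\Big). \label{KZf}
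\end{equation}
The constraints (\ref{con}) appear as a constant term. The same equation with a Cartan element in place of $f$ was studied in \cite{FMTV}.

We may also project (\ref{KZ}) on the part of $M_0$ where ${\rm Re}\,S_0$ is below a given bound. This too gives a closed finite system, since creation modes raise $S_0$. Introduce $y_0=z_1$ and $y_i=z_{i+1}/z_i$. In both systems $y_i\partial/\partial y_i$ acts by a matrix which is holomorphic for $|y_1|,\dots,|y_{n-1}|<1$. The exponents in our series are bounded below and lie in finitely many classes modulo integers, and the powers of logarithms are bounded. Such formal solutions converge at a regular singular point. So $G$ and all matrix elements of $P(v)$ converge for $|z_1|>\dots>|z_n|>0$, and they continue along any path of distinct points. The Ward identities extend this to descendants.

The coefficients of $G$ span $(M_0)_f$ by (\ref{red}). So the $r_1\cdots r_n$ rows of $G$ are linearly independent solutions of (\ref{KZf}). Hence {\it $G$ is a fundamental solution, invertible at every point.} By (\ref{GU}) the blocks of the constrained model form an invertible matrix with the same monodromy.

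As a check take $\g=sl(2)$, $x={\rm diag}(\frac12,-\frac12)$ and two doublets, with $fv_+=v_-$. We may choose $\psi_+=v_+$ and $\psi_-=-\kappa L_{-1}v_+$. Then (\ref{KZf}) gives
\begin{align*}
\langle\psi_-\otimes\psi_+\rangle&=-\kappa\partial_1G_{++}=G_{-+}-\frac{G_{++}}{2z_{12}},\\
\langle\psi_+\otimes\psi_-\rangle&=-\kappa\partial_2G_{++}=G_{+-}+\frac{G_{++}}{2z_{12}},
\end{align*}
which has the triangular form (\ref{GU}). It also gives $\kappa\partial_1G_{-+}=(G_{+-}-\frac12G_{-+})/z_{12}$. Eliminating the mixed components we find
\[
\Big(\kappa\,\partial_1^2-\frac{\partial_2}{z_{12}}-\frac{\Delta}{z_{12}^2}\Big)G_{++}=0,\qquad\Delta=\frac3{4\kappa}-\frac12 .
\]
This is the null-vector equation of the Virasoro algebra at level two. A reduction of the $sl(2)$ KZ equation to such equations was studied earlier in \cite{FGPP}.

\subsection{The exchange algebra at any non-critical level}

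Let $P^s$ be the product with the operators arranged in another order $s(1),\dots,s(n)$, and let $M_0^s$ be its target. Continue it along a path to a point $z$ in the domain of $P$. We first show that
\begin{equation}
P=B\circ P^s \label{PB}
\end{equation}
with an isomorphism $B:M_0^s\to M_0$ depending only on the homotopy class of the path.

At the point $z$ both $P$ and $P^s$ commute with $\g\otimes\mathcal O$, since the Ward identities survive continuation. So they extend to maps from the space $\hat X$ of subsection 4.1 to the completions of $M_0$ and $M_0^s$. On $X/X_1$ they induce the matrices $G$ for $f=0$, which are invertible. All three modules are free over the completion of $U(\fa)$, so both maps are isomorphisms. They commute with $S_0$, and thus define $B$ with (\ref{PB}) valid at $z$. A derivative $\partial_i$ amounts to acting with $S_{-1}$ on $M_i$. So all derivatives of $P-B\circ P^s$ vanish at $z$, and (\ref{PB}) holds identically.

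Next we show that any such relation between products or iterates of chiral vertex operators descends to the constrained model. This needs care, because the weight spaces of $C(M_0)$ may be infinite-dimensional. A finiteness argument of the following kind is used in \cite{AL}.

With $D$ given by (\ref{D}), the operator $\Gamma=D-L_0$ is the sum of $J^x_{(0)}$ and a charge of the ghosts. So it is conserved by all chiral vertex operators. For fixed cocycles $u_i$, every coefficient of their product lies in a fixed finite sum of generalized eigenspaces of $\Gamma$. There each weight space is finite-dimensional, since the generalized eigenspaces of $D$ are.

Now lift a homogeneous functional on $H(M_0)$ to a homogeneous functional on $C(M_0)$ vanishing on exact vectors. By the last paragraph, the resulting matrix element is a finite sum of ordinary matrix elements of the unconstrained model, multiplied by correlation functions of free fields. The latter are rational functions, independent of the order and bracketing of the fields up to the parity sign. So convergence, analytic continuation and the relation itself all descend.

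Applied to (\ref{PB}) this gives the exchange algebra
\begin{equation}
\Psi(w_1,z_1)\cdots\Psi(w_n,z_n)|0\rangle=\pm H(B)\,\Psi(w_{s(1)},z_{s(1)})\cdots\Psi(w_{s(n)},z_{s(n)})|0\rangle \label{EA}
\end{equation}
for all $w_i\in H(M_i)$. On the quotients by $C_1$, the isomorphism $H(B)$ is the connection matrix between the two fundamental solutions of (\ref{KZf}). It holds in particular for $psl(2|2)$ and $psl(4|4)$ at any $k\ne0$.

Let $\g$ now be a Lie algebra. Then $\K$ is the category of $C_1$-cofinite grading-restricted generalized $V$-modules, and it is a braided tensor category under $\boxtimes$. This is shown in \cite{KL,Zh} for $\kappa\notin\mathbb Q_{\ge0}$, and in \cite{Hu} for the corresponding category of any vertex operator algebra. The associativity and braiding isomorphisms are the unique module maps satisfying, for universal operators,
\begin{align*}
\mathcal A\big(\Y(u_1,z_1)\Y(u_2,z_2)u_3\big)&=\Y(\Y(u_1,z_{12})u_2,z_2)u_3,\qquad z_1>z_2>z_{12}>0,\\
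\mathcal B\big(\Y(u_1,z)u_2\big)&=e^{zS_{-1}}\Y(u_2,e^{\pi i}z)u_1 .
\end{align*}
Both relations descend, with $S_{-1}$ replaced by $L_{-1}$. The reduced operators are universal by (I). So the modules $H(M)$ are closed under fusion, and $H(\mathcal A)$, $H(\mathcal B)$ are their associativity and braiding isomorphisms as $\W$-modules. The action of $V$ on $M$ reduces to that of $\W$ on $H(M)$, so the unit is preserved too. Thus {\it $H$ is a braided tensor functor}, and (II) is proved.

\subsection{Irrational levels and the $R$-matrix}

Let $\g$ be a Lie algebra and $\kappa\notin\mathbb Q$. We use the following theorem \cite{KL,Zh,NT}. The category $\K$ is semisimple, and its simple objects are the Weyl modules $V_\lambda$ with $\lambda$ dominant integral. As a braided tensor category it is equivalent to the category of finite-dimensional weight modules of $U_q(\g)$, with $V_\lambda$ sent to the irreducible module $E^q_\lambda$. Here $q=e^{\pi i/\kappa}$ in our normalization of the roots. In particular every object of $\K$ has a dual.

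We first show that $H$ is fully faithful. A tensor functor preserves duals. So the map $\Hom(M,M')\to\Hom_\W(H(M),H(M'))$ is identified with
\[
\Hom(V,M'\boxtimes M^*)\to\Hom_\W\big(\W,H(M'\boxtimes M^*)\big).
\]
By semisimplicity it suffices to replace $M'\boxtimes M^*$ by $V_\nu$. A map from $\W$ is determined by the image of the vacuum, which has weight $0$. By (\ref{char}) the weights of $H(V_\nu)$ lie in $(\nu|\nu+2\rho)/2\kappa+\mathbb Q$, where $\rho$ is the Weyl vector. For $\nu\ne0$ this set does not contain $0$, and both sides vanish. For $\nu=0$ both are spanned by the identity. Therefore {\it $H$ is a braided tensor equivalence onto the full subcategory of finite sums of the $H(V_\lambda)$}, for every $\g$ and $f$.

Now we attach quantum group indices, as is done for the unconstrained model in \cite{MR}. By the above equivalences each homomorphism $p:E^q_\lambda\otimes E^q_\mu\to E^q_\nu$ gives an operator $\Psi[p]$, and every chiral vertex operator of that type arises exactly once. Decompose $E^q_\lambda\otimes E^q_\mu$ into irreducible modules, with projections $p_s$ and inclusions $\iota_s$. Let $e^a$ be a basis of $(E^q_\lambda)^*$. On the state space $\oplus_\mu H(V_\mu)\otimes(E^q_\mu)^*$ we define, for $w\in H(V_\lambda)$,
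\begin{equation}
\Psi^a(w,z)(w'\otimes\gamma)=\sum_s\Psi[p_s](w,z)w'\otimes\big((e^a\otimes\gamma)\circ\iota_s\big). \label{field}
\end{equation}
This does not depend on the decomposition. For $w=v$ with $\g_{>0}v=0$ it is the quantum counterpart of the primary $gv$.

A product of two such fields takes the form
\[
\Psi^a(w_1,z_1)\Psi^b(w_2,z_2)(w'\otimes\gamma)=\sum_s\Pi_{12}[p_s]\,w'\otimes\big((e^a\otimes e^b\otimes\gamma)\circ\iota_s\big).
\]
Now $(p_s,\iota_s)$ is any decomposition of $E^q_{\lambda_1}\otimes E^q_{\lambda_2}\otimes E^q_\mu$, and $\Pi_{12}[p]$ is the linear combination of operator products corresponding to $p$.

Let $z_i$ tend to $e^{i\sigma_i}$, with $0<|\sigma_{12}|<2\pi$. Since $H$ is a braided tensor functor, we have $\Pi_{12}[p]=\Pi_{21}[p\circ(R^\pm\tau\otimes1)]$. Here $\tau$ is the flip and the sign is that of $\sigma_{12}$. In terms of the universal $R$-matrix, $R^+=R_{21}$ and $R^-=R_{12}^{-1}$. The maps $p_s\circ(R^\pm\tau\otimes1)$ and $(R^\pm\tau\otimes1)^{-1}\circ\iota_s$ form a decomposition of $E^q_{\lambda_2}\otimes E^q_{\lambda_1}\otimes E^q_\mu$. Rewriting the sum in terms of them, we obtain
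\begin{equation}
\Psi^a(w_1,z_1)\Psi^b(w_2,z_2)=\big[\theta(\sigma_{12})R^++\theta(-\sigma_{12})R^-\big]^{ab}_{cd}\,\Psi^d(w_2,z_2)\Psi^c(w_1,z_1). \label{QEA}
\end{equation}
With the coproduct chosen to match $r^+$, the matrices have the expansion
\[
R^\pm=1+\frac{2\pi i}\kappa\,r^\pm+O(\kappa^{-2}).
\]
So (\ref{QEA}) deforms (\ref{CEA}) under the correspondence $[\ ,\ ]=i\{\ ,\ \}$, with $k$ shifted to $k+h^\vee$. This proves (III).

\section{Conclusions}

We have shown that constraining a WZWN model commutes with fusion and braiding, for every simple Lie algebra, every nilpotent constraint and every non-critical level. The essential point was to project the outgoing states by the shifted currents. The Ward identities then relate the constrained and unconstrained blocks by a unipotent matrix, which cannot degenerate at any non-critical level. A comparison of characters showed that the constrained model has no further chiral vertex operators between the reduced modules. Neither step needs semisimplicity, so logarithmic modules and supergroups are included.

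Some limits should be noted. At rational levels $H$ is not an equivalence in general, since for $f\ne0$ it annihilates integrable modules \cite{Ar}. There we have the exchange algebra in the form (\ref{EA}), and we do not claim the form (\ref{QEA}). For superalgebras we proved (\ref{main}) only for standard modules. Subsection 4.3 would extend it to all of $\K$ wherever $H$ is exact. We have not considered the reductions twisted by coweights, which are treated at irrational levels in \cite{CDN,AL}.

\appendix

\section{Cohomology of standard modules by the Kac-Wakimoto method}

We prove that for a standard module $H^i(M)=0$ for $i\ne0$, that (\ref{pi}) is bijective, and that (\ref{char}) holds. The method is that of \cite{BT,KW}, where it is carried out for the vacuum module.

Let $M$ first be the Weyl module induced from $E$. We recall the following from \cite{KW}. Let $\hat J^a$ be $J^a$ plus its ghost bilinear. The fields $\hat J^a$ with $a\in\g_{\le0}$, together with $c^\alpha$ and $\Phi_\alpha$, close linearly under commutators, up to central terms. For $a\in\g_j$, $j\le0$, one has
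\begin{equation}
Q\hat J^a=\sum_\beta([f,a]|u_\beta)c^\beta+\cdots,\qquad Q\Phi_\alpha=\sum_\beta(f|[u_\beta,u_\alpha])c^\beta . \label{Q1}
\end{equation}
The dots stand for multiples of three kinds of terms: $:\!c^\beta\hat J^{[a,u_\beta]}\!:$ with $j+j_\beta\le0$, $c^\beta\Phi_{[a,u_\beta]}$ with $j+j_\beta=\frac12$, and $\partial c^\beta$ with $j+j_\beta=0$. Further, $Qc^\alpha$ is a sum of terms $c^\beta c^\gamma$ with $j_\beta+j_\gamma=j_\alpha$. On $v\in E$ the definition of $Q$ gives
\[
Qv=\sum_\alpha\pm c^\alpha_{(-1)}u_\alpha v .
\]
So the space $C^-$ generated from $E$ by these fields is a subcomplex. Its weight spaces are finite-dimensional, since these fields have positive weights.

The creation modes of $b_\alpha$ and $Qb_\alpha$ span a Lie superalgebra $\mathfrak c$, on which $Q$ has no cohomology. Filtering by the number of currents and using the PBW theorem, we get $C(M)=U(\mathfrak c)\otimes C^-$ as complexes. The cohomology of $U(\mathfrak c)$ is $\mathbb C$. So $C(M)$ and $C^-$ have the same cohomology.

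We assign degrees by
\[
\deg\hat J^a=j-\tfrac12,\qquad\deg c^\alpha=\tfrac12-j_\alpha,\qquad\deg\Phi_\alpha=0,
\]
and give $v\in E$ the real part of its generalized eigenvalue under $x$. Filter $C^-$ by the spans of the monomials of degree at least $p$. Every non-zero commutator involving $\hat J$ raises the degree, and so does the action of $\hat J_{(0)}$ on $E$. The two terms written out in (\ref{Q1}) preserve the degree. All other terms of $Q$ listed above raise it by at least $\frac12$.

The associated graded complex is therefore $E$ times a free supercommutative algebra, with the linear differential written out in (\ref{Q1}). Because the pair $(x,f)$ is good, this differential maps the span of the $\hat J^a$ and $\Phi_\alpha$ onto that of the $c^\alpha$. Its kernel is the centralizer $\g^f$. So the graded cohomology is
\[
{\rm Sym}\big(t^{-1}\g^f[t^{-1}]\big)\otimes E,
\]
all at ghost number $0$. The filtration is finite on each weight space, and the spectral sequence degenerates. This proves the vanishing and (\ref{char}).

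For $E=\mathbb C$ we obtain generators $W^a\in\W$, $a\in\g^f$, with leading terms $\hat J^a$. For general $E$ we obtain cocycles $\psi_v$ with leading term $v$. By subtracting cocycles $\psi_{v'}$ of higher degree we may arrange that every other term of $\psi_v$ contains a creation mode. Then $\pi(\psi_v)=v$, since $\hat J^a$ with $a\in\g_{\le0}$ has no constant term when written in the basic fields. Comparing leading terms, the ordered monomials in the creation modes of the $W^a$ acting on the $\psi_v$ form a basis of $H(M)$. So the $\psi_v$ span $H(M)/C_1(H(M))$, and (\ref{pi}) is bijective.

Finally let $0\to M'\to M\to M''\to0$ be an exact sequence of standard modules, and suppose the claims hold for $M'$ and $M''$. The long exact sequence gives the vanishing for $M$ and a short exact sequence of the modules $H$. The sequence $0\to M'_f\to M_f\to M''_f\to0$ is exact because $M''$ is free over $U(\fa)$. Hence (\ref{char}) holds for $M$. Taking the quotient by $C_1$ is right exact, so a diagram chase shows that (\ref{pi}) is bijective for $M$. Induction on the rank completes the proof.

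\end{document}
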